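\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\bg}{{\mathbf g}}
\newcommand{\en}{{\mathsf e}}
\newcommand{\mi}{{\mathsf i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
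\newcommand{\ad}{\operatorname{ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}

\title{Exponential Equidistribution on Homogeneous Spaces for Actions of
Zariski Dense Subgroups of Split Semisimple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The equidistribution theorem of Benoist and Quint is given an
exponential rate for groups whose Zariski closure is smaller than the
ambient group. Let $G/\Gamma$ be the quotient of a simple Lie group
defined over $\QQ$ by an arithmetic lattice, and let $H$ be any proper
split semisimple subgroup of $G$. Let $\mu$ be a compactly supported
probability measure on $H$ whose support generates a Zariski dense
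subgroup. Then the $\mu$-walk started at any point of $G/\Gamma$
equidistributes exponentially fast, except for the delay caused by
nearby $H$-invariant homogeneous subsets of small height. No arithmetic
condition is imposed on $\mu$, and none on the centralizer of $H$ or on
the subgroups between $H$ and $G$. A corresponding result is proved for
products of simple groups.
\end{abstract}

\section{Introduction}

Ratner \cite{Ra} proved that orbit closures of connected groups
generated by unipotent elements are homogeneous, and Shah \cite{Sh}
removed the connectedness assumption. The introduction of \cite{Sh}
ends by asking what happens for a group $W$ which may contain no
unipotent element, only its Zariski closure $H$ being generated by
them. The example offered there is a Zariski dense subgroup of
$\SL_2(\RR)$. For semisimple $H$ the question was answered by Benoist
and Quint \cite{BQ1,BQ3,BQ4}: every $W$-orbit has homogeneous closure,
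and random walks on $W$ equidistribute in it in the Ces\`aro sense.
Their proof gives no rate. B\'enard and He \cite{BH1,BH2} obtained an
exponential rate when $W$ is Zariski dense in the ambient simple group
$G$. If $H$ is smaller than $G$, then $H$ acts reducibly on the Lie
algebra of $G$, it may have a large centralizer, and there may be
continuous families of intermediate subgroups. In this article we prove
an exponential rate in that situation, for every split semisimple $H$.

\bigskip\noindent{\it Notation.}
Let $G=G_1\times\dots\times G_J$, where each $G_i$ is the identity
component of the group of real points of a linear algebraic
$\QQ$-group, is noncompact, and has simple Lie algebra $\fg_i$. Let
$\Gamma_i\subset G_i$ be an arithmetic lattice consisting of rational
points. Put $\Gamma=\prod\Gamma_i$, $X_i=G_i/\Gamma_i$, $X=G/\Gamma$
and $\fg=\bigoplus\fg_i$, and denote the projections to the factors by
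$p_i$. A Euclidean norm on $\fg$ defines a right invariant metric on
$G$ and a metric on $X$. Let $m_X$ be the invariant probability
measure. For a probability measure $\nu$ on $X$, and likewise on $X_i$,
put
\[
\Delta(\nu)=\sup\Bigl\{\Bigl|\int f\,d\nu-\int f\,dm_X\Bigr|:
\|f\|_\infty+\operatorname{Lip}(f)\le1\Bigr\}.
\]

Let $H\subset G$ be a connected $\RR$-split semisimple subgroup, with
Lie algebra $\fh$, such that every $p_i(H)$ is nontrivial. Let $\mu$ be
a compactly supported probability measure on $H$ whose support
generates a Zariski dense subgroup $W$ of $H$. Let $\mu^n_x$ be the law
of $g_n\cdots g_1x$, where the $g_j$ are independent with law $\mu$.

Fix a $\Gamma$-stable rational lattice
$\fg_\ZZ=\bigoplus\fg_{i,\ZZ}$. To a rational subspace of $\fg$ we
attach the exterior product of a basis of its points in $\fg_\ZZ$. Let
$\cV\subset\bigwedge\fg$ be the set of vectors attached to the rational
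subspaces which are not ideals. Write $w\in\bigwedge\fg$ as $w^0+w'$,
where $w^0$ is fixed by $H$ and $w'$ lies in the sum of the nontrivial
irreducible submodules. For $x=g\Gamma$ and $R\ge2$ define
\[
\omega_R(x)=\min\bigl(\{1\}\cup\{\|(gv)'\|:v\in\cV,\ \|gv\|\le R\}\bigr).
\]
If $(gv)'=0$, then $Hx$ lies in the closed orbit
$g\operatorname{Stab}_G(v)\Gamma/\Gamma$ of a proper subgroup. Thus
$\omega_R(x)$ measures how close $x$ is to being trapped in such an
orbit of height at most $R$. It is also small when $x$ is far out in a
cusp.

\begin{theorem}\label{thm:main}
Suppose that $p_i(H)\ne G_i$ for all $i$; for instance, let $G$ be
simple and $H\neq G$. There is a constant $A=A(X,\mu)$ such that for
all $x\in X$ and $R\ge2$,
\[
\Delta(\mu^n_x)\le A R^{-1/A}\qquad\text{whenever}\qquad
n\ge A\log\bigl(R/\omega_R(x)\bigr).
\]
\end{theorem}

For example, the theorem applies on $\SL_d(\RR)/\SL_d(\ZZ)$ to a
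Zariski dense subgroup of $\SL_2(\RR)$, embedded by any nontrivial
representation of dimension $d\ge3$. The term $\log(1/\omega_R(x))$
cannot be omitted, since one step multiplies $\|(gv)'\|$ by a bounded
factor and does not change $(gv)^0$.

If $H$ maps onto a factor, then finite orbits in that factor are a
further obstruction. The next result shows that equidistribution in
such factors is the only additional requirement.

\begin{theorem}\label{thm:product}
There is a constant $A=A(X,\mu)$ with the following property. Let
$x\in X$, $R\ge2$ and $n\ge A\log(R/\omega_R(x))$. Suppose that
$\Delta(\mu^m_{p_i(x)})\le R^{-1}$ for all $m\ge n/2$ and all $i$ with
$p_i(H)=G_i$. Then $\Delta(\mu^n_x)\le AR^{-1/A}$.
\end{theorem}

From Theorem~\ref{thm:main} we obtain quantitative statements about the
two objects of Shah's question, invariant measures and orbit closures.

\begin{corollary}\label{cor:measure}
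In the setting of Theorem~\ref{thm:main}, the following hold for a
suitable $A$ and all $R\ge A$.
\begin{enumerate}
\item If $\nu$ is a $W$-invariant, or merely $\mu$-stationary,
probability measure and $\omega_R>0$ almost everywhere, then
$\Delta(\nu)\le AR^{-1/A}$.
\item If $n\ge A\log(R/\omega_R(x))$, then $(\supp\mu)^nx$ meets every
embedded ball of radius $R^{-1/A}$ in $X$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:algebraic}
In the setting of Theorem~\ref{thm:main}, suppose that $\fh$ and $g$
are defined over a number field, and put $x=g\Gamma$. If $Wx$ is dense,
then $\Delta(\mu^n_x)\le Ce^{-cn}$ for some $C,c>0$ and all $n$.
\end{corollary}

For measures with algebraic entries, the hypothesis of
Theorem~\ref{thm:product} is supplied by \cite{BH2}. Let
$F_{i,R}\subset X_i$ be the set of points whose $W$-orbit has at most
$R$ elements. The next result covers, in particular, diagonal actions
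on products.

\begin{corollary}\label{cor:product}
Suppose that $\supp\mu$ is finite and consists of matrices with
algebraic entries. For a suitable $A$ we have
$\Delta(\mu^n_x)\le AR^{-1/A}$ whenever $n\ge A\log(R/\omega_R(x))$
and, for each $i$ with $p_i(H)=G_i$,
\[
n\ge A\log R+A\dist(p_i(x),e\Gamma_i)+A\,|\log\dist(p_i(x),F_{i,R})|.
\]
The last term is omitted if $F_{i,R}$ is empty.
\end{corollary}

Exponential rates were known for linear walks on tori \cite{BFLM,HS},
and for $H=G$ simple, split or not \cite{BH1,BH2}. For actions of
connected unipotent groups, polynomial rates have been obtained in a
number of cases \cite{LMW,Y,Lin}, and \cite{LMY} announces such a
result for products of forms of $\SL_2$, where intermediate subgroups
occur. To our knowledge no general rate was known for Zariski dense
subgroups of a proper subgroup $H$.

Those works increase a dimension step by step. We argue differently.
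If the theorem fails, there is a sequence of scales $\delta\to0$ at
which the walk, conditioned on an event of probability
$\delta^{o(1)}$, has less than full entropy. Among all such conditioned
walks we choose one of least limiting entropy. It cannot lose entropy
by further conditioning, so it forgets its remote past. This replaces
the ergodic theorem, and allows a drift argument to be run at
polynomial scales.

Several ingredients have known sources. The comparison of nearby
trajectories is modelled on the exponential drift of \cite{BQ1,BQ3};
see also \cite{EL}. The enlargement of an invariance algebra, ending in
a closing lemma, follows the pattern of Ratner's work and of
\cite{EMV}. Section~\ref{sec:mono} is an entropy version of the
subcritical multislicing and submodular inequalities of
\cite{BH1,BH2}. The passage from large dimension to equidistribution is
as in \cite{LMW,BH1}. Normalized entropy along an ultrafilter is close
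to Hrushovski's coarse dimension \cite{Hr}, and minimization of an
entropy functional is the method of \cite{GGMT}.

The constant $A$ comes from a compactness argument and is not explicit.
Splitness of $H$ is needed in order to apply a theorem of J.~Li
\cite{Li} on the Iwasawa cocycle. We do not treat nonsplit $H$, nor
rates of equidistribution inside proper orbit closures.

\section{Preliminary Results}

In this section we collect facts about random products, recurrence and
spectral gap. The letters $c$ and $C$ denote small and large positive
constants, which may change from one occurrence to the next.

\bigskip\noindent{\it Notation.}
Let $H=K\exp(\fa)N$ be an Iwasawa decomposition, $r=\dim\fa$, and $M$
the centralizer of $\fa$ in $K$; it is finite. For $g\in H$ and
$k\in K$ write
\[
g=k_g^+\exp(\kappa(g))(k_g^-)^{-1},\qquad
gk\in(g\cdot k)\exp(\sigma(g,k))N
\]
for the Cartan and Iwasawa decompositions. We give every representation
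of $H$ a Euclidean norm for which $K$ is orthogonal and $\fa$ is
symmetric; the theorems do not depend on the choice of the norm on
$\fg$. In an irreducible representation, $\chi$ denotes the highest
weight and $v_+$ a unit vector of that weight. For each simple root
$\alpha$ fix an irreducible representation $V_\alpha$ whose highest
weight $\chi_\alpha$ is a positive multiple of the corresponding
fundamental weight. The Lyapunov vector $\sigma_\mu$ of $\mu$ lies in
the open Weyl chamber \cite[Theorem~10.9]{BQ5}.

Let $\hgt(g\Gamma)$ be the maximum of $1$ and the reciprocal of the
length of a shortest nonzero vector of $\Ad(g)\fg_\ZZ$. The injectivity
radius at $x$ is at least $c\hgt(x)^{-C}$, and $x$ has a representative
$\hat x\in G$ with $\|\hat x^{\pm1}\|\le C\hgt(x)^C$; see
\cite[Section~2]{LMMS}. We fix such representatives measurably.

\begin{proposition}[{\cite[Chapters 13 and 14]{BQ5}}]\label{prop:LD}
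Fix $\eps>0$, an irreducible representation $V$ of $H$, and a degree.
For any $k_0\in K$, $v\in V$ and polynomial $F$ of that degree on $K$,
the following hold outside a set of $g$ of $\mu^{*n}$-measure at most
$Ce^{-cn}$, where $c,C$ do not depend on $k_0,v,F$.
\begin{enumerate}
\item $\|\kappa(g)-n\sigma_\mu\|\le\eps n$ and
$\|\sigma(g,k_0)-n\sigma_\mu\|\le\eps n$.
\item $\|gv\|\ge e^{(\chi(\sigma_\mu)-\eps)n}\|v\|$.
\item $|F(k)|\ge e^{-\eps n}\sup|F|$ for all $k\in k_g^+M\cup k_g^-M$.
\end{enumerate}
\end{proposition}

Statement 3 is usually given for $F(k)=f(kv_+)$, with $f$ a linear
form. Every right $M$-invariant polynomial has this form in a suitable
irreducible representation, and the general case follows by considering
$\prod_{m\in M}F(km)$.

\begin{theorem}[{Li \cite[Theorem 1.1]{Li}}]\label{thm:Li}
For $\vartheta\in\fa^*$ and a function $f$ on $K/M$ put
$P_\vartheta f(k)=\int e^{i\vartheta(\sigma(g,k))}f(g\cdot k)\,d\mu(g)$.
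For small $\gamma>0$ there are $c,C$ such that
$\|P_\vartheta^nf\|_{C^\gamma}\le
C\|\vartheta\|^{2\gamma}e^{-cn}\|f\|_{C^\gamma}$ for all $n$ and all
$\|\vartheta\|\ge C$.
\end{theorem}

\begin{corollary}\label{cor:smooth}
There is $c_0>0$ such that for all $k\in K$, all $h\in H$ with
$\|\kappa(h)\|\le c_0n$, and all balls $D\subset\fa$ of radius
$\eps\in[e^{-c_0n},1]$, we have
$\mu^{*n}\{g:\sigma(hg,k)\in D\}\le C\eps^r$.
\end{corollary}

\begin{proof}
Majorize $1_D$ by a function whose Fourier transform is bounded by
$C\eps^r$ and supported in $\|\vartheta\|\le1/\eps$. Bounded
frequencies contribute $O(\eps^r)$. For the others apply the theorem to
$f=e^{i\vartheta(\sigma(h,\cdot))}$, whose norm is at most
$Ce^{Cc_0n}$. They contribute at most $Ce^{(Cc_0-c)n}$, which is
$O(\eps^r)$ if $c_0$ is small.
\end{proof}

\begin{theorem}[Benoist and Quint {\cite[Section 5]{BQ2}}]\label{thm:BQ}
There is a function $f:X\to[1,\infty]$ such that for all $x$ and $n$,
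\[
\int f\,d\mu^n_x\le Ce^{-cn}f(x)+C,\qquad
c\hgt(x)^c\le f(x)\le C\omega_2(x)^{-C}.
\]
\end{theorem}

Here $f-1$ is a small power of their function on the space of lattices
in $\fg$. That function is a maximum over the decomposable lattice
vectors $v$ for which $\|v^0\|$ is below a small constant; this
excludes the ideals. Such a vector contributes the minimum of certain
negative powers of the norms of its nontrivial isotypic components. The
two bounds on $f$ are immediate from this.

\begin{proposition}\label{prop:avoid}
There is an integer $A_1$ with the following property. Let
$R\ge2R_1\ge4$ and $m\ge C\log(2/\omega_R(x))$, and put
$y_j=g_j\cdots g_1\hat x$. Then $\int\hgt^c\,d\mu_x^m\le C$. If
$\ell\ge A_1\log R_1$, the probability that some $v\in\cV$ satisfies
both $\|y_mv\|\le R_1$ and $\|y_{m+\ell}v\|\le R_1$ is at most
$CR_1^{-c}$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:BQ} the moment bound holds at all times
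$j\ge m_0:=\lceil C\log(2/\omega_R(x))\rceil$. By
Proposition~\ref{prop:LD} there is $\lambda>0$ such that, for each
$w\in\bigwedge\fg$, $n$ steps multiply $\|w'\|$ by at least
$e^{\lambda n}$, with probability at least $1-Ce^{-cn}$.

Let $v$ be as in the statement. The component $(y_jv)^0$ is independent
of $j$ and has norm at most $R_1$. Hence
$\|(y_0v)'\|\ge\omega_R(x)$. If the constant in the lower bound for $m$
is large, it follows that $\|(y_{m_0}v)'\|\ge e^{-\lambda(m-m_0)/2}$.
Let $j\in[m_0,m]$ be the last time at which $\|(y_jv)'\|\ge1$, and let
$j=m_0$ if there is none. Then $\|y_jv\|\le CR_1$. During the next
$n=m+\ell-j$ steps, the norm of the nonfixed component is multiplied by
at most $R_1e^{\lambda(m-j)/2}<e^{\lambda n}$.

Now fix $j$. Outside an event of probability $Ce^{-c\eps n}$ we have
$\hgt(y_j\Gamma)\le e^{\eps n}$, and then there are at most
$(CR_1e^{\eps n})^C$ vectors $v\in\cV$ with $\|y_jv\|\le CR_1$. For
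each of them such slow growth has probability at most $Ce^{-cn}$. Take
$\eps$ small and $A_1$ large, and sum over $n\ge\ell$.
\end{proof}

The averaging operator $Pf(x)=\int f(gx)\,d\mu(g)$ satisfies
\begin{equation}\label{eq:gap}
\|P^nf\|_2\le Ce^{-cn}\|f\|_2\qquad(f\in L^2_0(X)).
\end{equation}
Indeed, $G_i$ has a spectral gap on $L^2_0(X_i)$ \cite{Be}, so a tensor
power of this representation is tempered. The same is then true of its
tensor product with any unitary representation, and $p_i(\supp\mu)$
generates a nonamenable closed subgroup of $G_i$; see \cite{Sha}.

\begin{lemma}\label{lem:regular}
Let $X'$ be $X$ or one of the $X_i$, and $d=\dim X'$. Call $y\in X'$
$(n,\eps)$-regular if $\mu^n_y(D)\le C_0\eps^d$ for every ball $D$ of
radius $\eps$. For a suitable $C_0$ and all $\eps<1$, the
$\eps e^{-Cn}$-neighbourhood of the set of points which are not
$(n,\eps)$-regular has measure at most $C\eps^{-2d}e^{-cn}$.
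\end{lemma}

\begin{proof}
Choose a family of balls $D'$ of radius $4\eps$, with bounded overlap,
such that every ball of radius $2\eps$ lies in one of them. A point of
the neighbourhood satisfies $P^n1_{D'}>C_0\eps^d$ for some $D'$. Apply
\eqref{eq:gap} and Chebyshev's inequality to each $D'$, and sum.
\end{proof}

We fix an integer $A_2$ so large that for $\eps=e^{-u}$ and
$n\ge A_2u$ this bound is $O(\eps)$.

\section{Entropy at Polynomial Scales}\label{sec:entropy}

\noindent{\it Notation.}
Fix a sequence of integers $T\to\infty$ and put $\delta=e^{-T}$. Until
the end of Section~\ref{sec:proof}, points, random variables and
subspaces are sequences indexed like $T$. The index is suppressed, and
limits are taken along a fixed nonprincipal ultrafilter. Exponents of
$\delta$, times and dimensions do not depend on the index unless we say
so.

An event is \emph{almost certain} if its probability tends to $1$. An
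estimate involving $o(1)$ means that the estimate with any fixed
positive tolerance is almost certain. A quantity is \emph{negligible}
if it is at most $\delta^\rho$ for every $\rho$. For a discrete random
variable $Y$ we write $\en(Y\mid Z)$ for the limit of its conditional
Shannon entropy divided by $T$. We write $\mi(Y;Z)$ for the
corresponding limit of the mutual information $I(Y;Z)$. We say that $Z$
\emph{determines} $Y$ if $\en(Y\mid Z)=0$. Variables whose entropy is
taken have at most $\delta^{-O(1)}$ values, so they may be altered on
events of vanishing probability.

Two devices will be used repeatedly.

\emph{Diagonalization.} Suppose that for every $j$ some sequence
satisfies, with tolerance $1/j$, the first $j$ of a countable list of
asymptotic conditions. Letting $j$ tend to infinity slowly with the
index, we obtain one sequence satisfying all of them.

\emph{Typical values.} Suppose that countably many conditions on the
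value of $Y$ are almost certain. Then we can choose a sequence of
values satisfying all of them, within any given set of values whose
probability is bounded below. By Markov's inequality, one admissible
kind of condition is that a nonnegative quantity of mean $o(T)$ be
$o(T)$.

A \emph{copy of $Y$ over $Z$} is a variable $Y^*$ which has the same
conditional law given $Z$, and is conditionally independent of all
variables introduced so far. If $Z_1$ is a function of $Y$ and $Y^*$ is
a copy of $Y$ over $(Z_1,Z_2)$, then
$I(Z_2,Y;Y^*\mid Z_1)=I(Z_2;Y^*\mid Z_1)\le I(Z_2;Y)$. Hence
\begin{equation}\label{eq:copy}
I(Z_2;Y^*\mid Y)\le I(Z_2;Y),\qquad I(Y;Y^*\mid Z_1)\le I(Z_2;Y).
\end{equation}

\subsection*{Cells}

In any normed space, $B_\rho$ is the ball of radius $\delta^\rho$ about
$0$. A \emph{box} is a symmetric convex set $\fb\subset\fg$ such that
$B_{\rho'}\subset\fb\subset B_\rho$ and
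$[\fb,\fb]\subset\delta^\eps\fb$ for some $\rho,\rho',\eps>0$. By the
Campbell--Hausdorff formula, $(\exp\fb)^2\subset\exp(3\fb)$. For small
$\eps'$, a maximal disjoint family of sets $\exp(\fb)y$ therefore
yields a partition of $\{\hgt\le\delta^{-\eps'}\}$ into cells, each
comparable to some $\exp(\fb)y$. The rest of $X$ forms one more cell.
Write $x\bmod\fb$ for the cell of $x$, and $x^\rho=x\bmod B_\rho$. We
use the same notation in vector spaces and in $K$. Put
$[\fb:\fb']=\lim T^{-1}\log(\vol\fb/\vol\fb')$.

All our random points satisfy $\hgt(x)\le\delta^{-o(1)}$. For them the
following rules result from counting cells. Multiplying a box by
$\delta^{o(1)}$ changes no entropy. If $\fb'\subset\fb$, then
$x\bmod\fb'$ determines $x\bmod\fb$, and
\[
\en(x\bmod\fb'\mid x\bmod\fb)\le[\fb:\fb'].
\]
The cells modulo $\fb$ and $\fb'$ together determine
$x\bmod\fb\cap\fb'$. Given $g$, the cells $x\bmod\fb$ and
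$gx\bmod\Ad(g)\fb$ determine each other. These statements also hold for
boxes which depend on variables that are conditioned upon.

\subsection*{Generic strings and admissible walks}

A string of $\lfloor tT\rfloor$ random elements of $\supp\mu$ is said
to have \emph{duration} $t$; durations are rational. A string $\bg$ is
\emph{generic over $Z$} if the expected relative entropy of its
conditional law given $Z$, with respect to the product of copies of
$\mu$, is $o(T)$. The chain rule and the data processing inequality
give the following.
\begin{enumerate}
\item[(G1)] A set of strings which depends on $Z$ and has product
measure at most $\delta^\eps$ is almost certainly avoided. If the
fibres of $\bg\mapsto\phi(\bg,Z)$ have product measure $O(\delta^d)$,
then $\en(\phi\mid Z)\ge d$.
\item[(G2)] $\mi(\bg;Z)=0$, and each block of $\bg$ is generic over $Z$
and the other steps.
\item[(G3)] If $\mi(\bg;Z'\mid Z)=0$, then $\bg$ is generic over
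$(Z,Z')$.
\end{enumerate}
In particular, Proposition~\ref{prop:LD} holds for the product of a
generic string with $o(T)$ in place of $\eps n$. Its data may depend on
$Z$.

A \emph{walk} is a random point $x_0\in X$ together with a string $\bg$
which is generic over $x_0$, and whose duration tends to infinity with
the index. Let $\bg_{s,t}$ be the block between times $s$ and $t$, and
$g_{s,t}$ its product. Put $x_t=g_{0,t}x_0$ and
$\tilde x_t=g_{0,t}\hat x_0$. The walk is \emph{admissible} if for all
rational $t\ge0$ and all integers $\rho\ge1$:
\begin{enumerate}
\item[(D1)] $\hgt(x_t)\le\delta^{-o(1)}$;
\item[(D2)] almost certainly no $v\in\cV$ satisfies both
$\|\tilde x_tv\|\le\delta^{-\rho}$ and
$\|\tilde x_{t+A_1\rho}v\|\le\delta^{-\rho}$;
\item[(D3)] if $p_i(H)=G_i$, then almost certainly $p_i(x_t)$ is
$(A_2\rho T,\delta^\rho)$-regular.
\end{enumerate}
Admissibility is preserved by restarting at a later time and by
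diagonalization. It is also preserved by conditioning on a typical
value of $Y$, provided that $\bg$ is generic over $(x_0,Y)$.

\begin{lemma}\label{lem:rankone}
Let $V$ be irreducible, and let $g$ be the product of a string of
duration $t$ which is generic over $(w,k_0)\in V\times K$. Put
$\bar g=\delta^{t\chi(\sigma_\mu)}g$. Then $\|\bar g\|=\delta^{o(1)}$,
and for $0<s\le t$,
\[
\bar gw=a\,\bar gk_0v_++O(\delta^{cs}\|w\|),\qquad
|a|=\delta^{o(1)}\|w\|,
\]
where $a$ is a function of $w$, $k_0$ and the initial block of duration
$s$.
\end{lemma}

\begin{proof}
Let $h$ be the product of that block and
$f=\langle k_h^-v_+,\cdot\rangle$. By Proposition~\ref{prop:LD},
$\bar h$ has norm $O(\delta^{cs})$ on $\ker f$, while $|f(w)|/\|w\|$
and $|f(k_0v_+)|$ are $\delta^{o(1)}$. Take $a=f(w)/f(k_0v_+)$. The
normalized product of the remaining steps has norm $\delta^{o(1)}$.
\end{proof}

A \emph{frame} for a walk is a random pair
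$\xi_0=(k_0,\Lambda_0)\in K\times\fa$ such that $\|\Lambda_0\|=o(T)$
and $\bg$ is generic over $(x_0,\xi_0)$. It evolves by
\[
\xi_t=(k_t,\Lambda_t)=
\bigl(g_{0,t}\cdot k_0,\ \Lambda_0+\sigma(g_{0,t},k_0)-tT\sigma_\mu\bigr),
\]
and $\xi_t$ is a frame for the walk restarted at time $t$. The vector
$e^{\chi(\Lambda_t)}k_tv_+$ is the image of
$e^{\chi(\Lambda_0)}k_0v_+$ under $\bar g_{0,t}$. Applying
Lemma~\ref{lem:rankone} in the spaces $V_\alpha$, we obtain, for each
$b>0$:
\begin{enumerate}
\item[(F1)] $\xi_0^b$ and $\bg$ determine $\xi_t^b$.
\item[(F2)] For $s\le t$, the coset $k_tM$ is within $\delta^{cs}$ of
$k^+_{g_{t-s,t}}M$. For two frames of the same string,
$\Lambda'_t-\Lambda_t$ is within $\delta^{cs}$ of
$\Lambda'_s-\Lambda_s$.
\end{enumerate}
Thus $k_t^b$ is determined by a final block of bounded duration.
Conditioning on that block and using Corollary~\ref{cor:smooth} with
(G1), we get:
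\begin{enumerate}
\item[(F3)] If $\bg$ is generic over $(\xi_0,Z)$ and $t$ is large in
terms of $b,b'$, then $\en(\Lambda_t^b\mid Z,k_t^{b'})=rb$ and
$\mi(Z;\xi_t^b)=0$.
\end{enumerate}

\section{Monotonicity of Entropy}\label{sec:mono}

The purpose of this section is to prove that entropy at a given scale
cannot decrease along a walk.

\begin{proposition}\label{prop:mono}
Let $(x_0,\bg)$ be admissible, with $\bg$ generic over $(x_0,Z)$. Then
for all $t\ge0$ and $\rho>0$,
\[
\en(x_t^\rho\mid Z,\bg)\ge\en(x_0^\rho\mid Z).
\]
\end{proposition}

\begin{lemma}\label{lem:proj}
Let $V$ be irreducible and let $E\subset V$ be stable under the Borel
subgroup opposite to $M\exp(\fa)N$. Let $w\in V$ be a bounded random
vector, and let $g$ be the product of a string $\bg$ of positive
duration which is generic over $(w,Z)$. Then for $\eta>0$,
\[
\en(w\bmod k_g^-E+B_\eta\mid Z,\bg)\ge
\frac{\codim E}{\dim V}\,\en(w^\eta\mid Z).
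\]
\end{lemma}

\begin{proof}
Take independent copies $\bg_1,\bg_2,\dots$ of $\bg$ over $(w,Z)$, with
corresponding subspaces $E_j=k^-_{g_j}E$. Any finite number of them are
jointly generic over $(w,Z)$. Consider the expressions $\mathsf E$
built from the $E_j$ by finitely many sums and intersections.

For a given expression, all its subexpressions have constant dimension
off the zero set of a nonzero polynomial $F$ on a power of $K$. By the
\L ojasiewicz inequality, the nonzero angles between the subspaces
involved are at least $c|F|^C$. By Proposition~\ref{prop:LD}(3) they
are therefore $\delta^{o(1)}$. Put
\[
\psi(\mathsf E)=\en(w\bmod\mathsf E+B_\eta\mid Z,\bg_1,\dots,\bg_q)
-\frac{\codim\mathsf E}{\dim V}\,\en(w^\eta\mid Z).
\]
By (G2) this does not depend on $q$, once $q$ is large. The cells of
$w$ modulo $\mathsf E+B_\eta$ and $\mathsf E'+B_\eta$ each determine
the cell for the sum. By the bound on the angles, together they
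determine the cell for the intersection. Hence
\[
\psi(\mathsf E+\mathsf E')+\psi(\mathsf E\cap\mathsf E')\le
\psi(\mathsf E)+\psi(\mathsf E'),\qquad\psi(0)=\psi(V)=0.
\]

Suppose that $u=\inf\psi<0$, and choose $\mathsf E$ with
$\psi(\mathsf E)\le u+\eps<0$. If $\mathsf E'$ is the same expression
in fresh variables, then $\psi(\mathsf E+\mathsf E')\le u+2\eps$. Since
$HE=KE$, the span of the generic values of $\mathsf E$ is
$H$-invariant. It is nonzero, so it equals $V$. Each repetition of the
doubling increases the dimension until $V$ is reached. This gives
$0\le u+2^{\dim V}\eps$, which is false for small $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mono}]
Fix a compact interval $I\subset(0,\infty)$. Let $\eps$ be small, with
$1/\eps$ and $t/\eps$ integers. We show that
\begin{equation}\label{eq:step}
\int_I\en(x_\eps^\rho\mid Z,\bg_{0,\eps})\,d\rho\ge
\int_IF(\rho)\,d\rho-O(\eps^2),\qquad F(\rho)=\en(x_0^\rho\mid Z).
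\end{equation}
This suffices. Indeed, apply it $t/\eps$ times, adjoining the earlier
steps to $Z$, and let $\eps\to0$. Both sides of the desired inequality
are Lipschitz in $\rho$, and the steps after time $t$ are irrelevant by
(G2).

Put $\eta=\eps^2$ and $k=k^-_{g_{0,\eps}}$. Let $\fg_\beta$ be the
weight spaces of $\fa$, and let $L$ be an integer exceeding all
$|\beta(\sigma_\mu)|$. All entropies below are conditional on $Z$ and
$\bg_{0,\eps}$. The cell $x_\eps^\rho$ is equivalent to $x_0\bmod\fc$,
where
\[
\fc=k\bigoplus_\beta\bigl(\fg_\beta\cap B_{\rho+\eps\beta(\sigma_\mu)}\bigr).
\]
The boxes $\fc_u=\fc+B_{\rho+u}$, with $u\in\eta\ZZ$ and
$|u|\le L\eps$, decrease from $B_{\rho-L\eps}$ to $\fc$, up to bounded
factors.

Write $x_0=\exp(\delta^{\rho+u}w)y$, where $y$ is the centre of the
cell $x_0^{\rho+u}$. Since $\eta<\rho+u$, the group law is additive in
$w$ to precision $\delta^\eta$. Let $E_u$ be the sum of the $\fg_\beta$
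with $\eps\beta(\sigma_\mu)<u+\eta$. Conditioning on the finer cell
$x_0^{\rho+u}$ gives
\[
\en(x_0\bmod\fc_{u+\eta}\mid x_0\bmod\fc_u)\ge
\en(w\bmod kE_u+B_\eta\mid x_0^{\rho+u}).
\]
Decompose $\fg=\bigoplus V_i$ into irreducibles, let $w_i$ be the
components of $w$, and put
\[
d_i(\rho+u)=\en(w_i^\eta\mid x_0^{\rho+u},w_1^\eta,\dots,w_{i-1}^\eta).
\]
Each $d_i$ is a difference of entropies of cells, hence is continuous.
We have $0\le d_i\le C\eta$ and
$\sum_id_i(\rho)=F(\rho+\eta)-F(\rho)$. The chain rule and
Lemma~\ref{lem:proj} now give
\[
\en(x_0\bmod\fc)\ge F(\rho-L\eps)+\sum_i\ \sum_{-L\eps\le u<L\eps}
\frac{\dim V_i-\dim(E_u\cap V_i)}{\dim V_i}\,d_i(\rho+u).
\]

Integrate over $I=[\rho_1,\rho_2]$. Replacing $d_i(\rho+u)$ by
$d_i(\rho)$ costs $O(\eps\eta)$ in each of $O(1/\eps)$ terms. Since
$\sigma_\mu$ has trace zero on $V_i$, the sum over $u$ of the
coefficients is $L/\eps+O(1)$. The double sum therefore contributes
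$L\eps(F(\rho_2)-F(\rho_1))+O(\eps^2)$. As $F$ is Lipschitz, the first
term contributes $\int_IF-L\eps(F(\rho_2)-F(\rho_1))+O(\eps^2)$. This
proves \eqref{eq:step}.
\end{proof}

\section{Extremal Walks and the Iwasawa Cocycle}\label{sec:extremal}

We assume from now on that admissible walks exist.

\bigskip\noindent{\bf Definition.}
Put
\[
\Phi(x\mid Z)=\sum_{\rho=1}^\infty2^{-\rho}\en(x^\rho\mid Z)\le2\dim G.
\]
Let $\varphi(t)$ be the infimum of $\Phi(x_t)$ over all admissible
walks. For $b\ge1$, let $\varphi_b(t)$ be the infimum of
$\Phi(x_t\mid\xi_t^b)$ over all admissible framed walks. Restarting
shows that these functions are nondecreasing; denote their limits by
$\varphi$ and $\varphi_b$. An admissible walk is \emph{extremal} if
$\Phi(x_t)=\varphi$ for all $t$.

\begin{lemma}\label{lem:extremal}
\begin{enumerate}
\item For an admissible framed walk with $\bg$ generic over
$(x_0,\xi_0,Y)$, we have $\Phi(x_t\mid\xi_t^b,Y)\ge\varphi_b(t)$.
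\item Extremal walks exist. For each $b$ there is an admissible framed
walk such that $\Phi(x_t\mid\xi_t^b)=\varphi_b$ for all $t$, and such
that $\en(x_t^\rho)$ and $\en(x_t^\rho\mid\xi_t^b)$ do not depend on
$t$, for each integer $\rho$.
\item For the walks in {\rm(2)}, $\mi(x_t^\rho;\bg_{0,t})=0$ for all
$t$ and $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) failed, the values of $Y$ for which the conditioned walk violates
the bound by a fixed amount would have probability bounded below. A
typical value among them would contradict the definition of
$\varphi_b(t)$.

By Proposition~\ref{prop:mono} and (F1), both $\en(x_t^\rho)$ and
$\en(x_t^\rho\mid\xi_t^b)$ are nondecreasing in $t$. Choose a framed
walk with $\Phi(x_{2j}\mid\xi_{2j}^b)\le\varphi_b+1/j$ and restart it
at time $j$. On the time interval $[0,j]$ its functional then lies
between $\varphi_b(j)$ and $\varphi_b+1/j$. Diagonalize. Restarting the
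result at time $j$ and diagonalizing once more makes the bounded
monotone functions $\en(x_t^\rho)$ constant. Extremal walks are
obtained in the same way, without frames.

Finally, $\en(x_t^\rho\mid\bg)\ge\en(x_0^\rho)=\en(x_t^\rho)$ for
integer $\rho$, which gives (3).
\end{proof}

\begin{lemma}\label{lem:piece}
Let $(x_0,\bg)$ be extremal and let $\bg$ be generic over $(x_0,Y)$.
Suppose that $\mi(Y;x_0^\rho)=0$ for all $\rho$. Then the walk
conditioned on a typical value of $Y$ is extremal. In particular,
conditioning on an event which depends on $Y$, and whose probability is
bounded below, preserves extremality, even without the assumption on
$\mi(Y;x_0^\rho)$.
\end{lemma}

\begin{proof}
Let $\Phi_t(y)$ be the sum defining $\Phi(x_t)$ for the walk conditioned
on $Y=y$, before passing to the limit. Almost certainly
$\Phi_t(Y)\ge\Phi_0(Y)-o(1)$ and $\Phi_t(Y)\ge\varphi(t)-o(1)$;
otherwise a suitable choice of values would contradict
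Proposition~\ref{prop:mono} or the definition of $\varphi(t)$. The mean
of $\Phi_t(Y)$ is at most $\varphi+o(1)$, and that of $\Phi_0(Y)$ tends
to $\varphi$. So $\Phi_t(Y)-\Phi_0(Y)\to0$ in probability. As $t$ is
arbitrary, $\Phi_0(Y)\ge\varphi-o(1)$, and hence all $\Phi_t(Y)$ tend
to $\varphi$ in probability. For the last assertion, replace $Y$ by the
indicator of the event.
\end{proof}

The displacement between two nearby trajectories depends on the frame.
We must therefore show that the frame carries no information about the
position. This is the main technical result of the section.

\begin{proposition}\label{prop:cocycle}
We have $\varphi_b=\varphi$ for every $b$.
\end{proposition}

The proof is a quadrilateral argument of Hopf type, applied to two
pasts and two futures. It uses the following lemma on cross ratios. Put
\[
I_s=\{\Lambda\in\fa:|\chi_\alpha(\Lambda)|\le
\delta^{s\alpha(\sigma_\mu)}\text{ for all simple }\alpha\}.
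\]

\begin{lemma}\label{lem:cross}
There are a rational $c_1>0$ and a constant $C$ as follows. Let
$(k,k')\in K^2$ be random, with $|F(k,k')|\ge\delta^{o(1)}$ for every
fixed nonzero polynomial $F$ on $K^2$. Let $g,h,h^*$ be the products of
strings of durations $s,s',s'$, with $s'\ge Cs$, which are jointly
generic over $(k,k')$. Then
\[
\beta=\sigma(hg,k')-\sigma(hg,k)-\sigma(h^*g,k')+\sigma(h^*g,k)
\]
lies in $\delta^{-o(1)}I_s$, and
$\en(\beta\bmod I_{(1+c_1)s})=[I_s:I_{(1+c_1)s}]$.
\end{lemma}

\begin{proof}
Fix $\alpha$ and work in $V_\alpha$, with $\chi=\chi_\alpha$. Put
$v=kv_+$, $v'=k'v_+$, $f=\langle k_h^-v_+,\cdot\rangle$ and
$f^*=\langle k_{h^*}^-v_+,\cdot\rangle$. As in Lemma~\ref{lem:rankone},
$\|hu\|=\|h\|\,|f(u)|(1+O(\delta^{cs'}))$ for $u=gv$ and $u=gv'$, and
similarly for $h^*$. Therefore
\[
\chi(\beta)=\log|1+\epsilon_\alpha|+O(\delta^{cs'}),\qquad
\epsilon_\alpha=\frac{(f\wedge f^*)(g(v'\wedge v))}{f(gv)\,f^*(gv')}.
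\]

In $\bigwedge^2V_\alpha$ the weight $2\chi-\alpha$ has multiplicity one
and exceeds all other weights on the open chamber. Let $u_+$ be a unit
vector of this weight. The component of $v'\wedge v$ in the submodule
generated by $u_+$ is a polynomial in $(k,k')$. It is not identically
zero, as one sees by moving $v'$ away from $v=v_+$ in the direction of
the root $-\alpha$. So its norm is $\delta^{o(1)}$. Put
$\varsigma=\sigma(g,k)$ and $k_1=g\cdot k$. Then
$gv=e^{\chi(\varsigma)}k_1v_+$, and Lemma~\ref{lem:rankone} gives
\begin{align*}
gv'&=a_1e^{\chi(\varsigma)}\bigl(k_1v_++O(\delta^{cs})\bigr),\\
g(v'\wedge v)&=a_2e^{(2\chi-\alpha)(\varsigma)}
\bigl(k_1u_++O(\delta^{cs})\bigr).
\end{align*}
Here $|a_1|,|a_2|=\delta^{o(1)}$, and these numbers depend only on $k$,
$k'$ and the first third of the string of $g$. The other irreducible
components of $\bigwedge^2V_\alpha$ grow more slowly and are absorbed
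in the error.

The quantities $f(k_1v_+)$, $f^*(k_1v_+)$ and
$(f\wedge f^*)(k_1u_+)$ are nonzero polynomials in
$(k_1,k_h^-,k^-_{h^*})$. By (F2) and Proposition~\ref{prop:LD}(3),
their absolute values are $\delta^{o(1)}$. By (F2) again, these
absolute values depend, up to an error $O(\delta^{cs})$, only on $h$,
$h^*$ and the last steps of $g$ of duration $c's$; here $c'$ is any
small constant, and $c$ depends on it. Since $s'\ge Cs$, we obtain
\[
|\chi_\alpha(\beta)|=C_\alpha e^{-\alpha(\varsigma)}(1+O(\delta^{cs})),
\qquad C_\alpha=\delta^{o(1)},
\]
where $C_\alpha$ does not depend on the remaining middle block of $g$.

As $\varsigma=sT\sigma_\mu+o(T)$, the first assertion follows. If $c_1$
is small, then, given everything except the middle block,
$\beta\bmod I_{(1+c_1)s}$ determines each $\alpha(\varsigma)$ to within
$\delta^{c_1s\alpha(\sigma_\mu)}$. By Corollary~\ref{cor:smooth} and
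(G1), this information has entropy at least
$\sum_\alpha c_1s\,\alpha(\sigma_\mu)=[I_s:I_{(1+c_1)s}]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cocycle}]
Clearly $\varphi_b\le\varphi$. Take the framed walk of
Lemma~\ref{lem:extremal}(2) and fix an integer $\rho$. The number
$\mi(x_t^\rho;\xi_t^b)$ does not depend on $t$, and we shall show that
it is zero. This gives $\varphi_b=\Phi(x_t)\ge\varphi(t)$ for all $t$,
as required.

\medskip\noindent{\it Two pasts.}
Fix $t_0$ large in terms of $b$, and let $t$ be much larger. Put
$Y_0=(x_0,\xi_0,\bg_{0,1})$. Let $Y_0'$ be a copy of $Y_0$ over the
cell $x_1^{\rho+Ct}$ and all the steps after time $1$. This defines a
second framed walk, marked by primes, with the same law. By
\eqref{eq:copy}, the common steps are generic over $(Y_0,Y_0')$. By
Lemma~\ref{lem:extremal}(3), the string $\bg'_{0,1}$ is generic over
the data used to make the copy, and hence over $Y_0$. By (F2) and
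Proposition~\ref{prop:LD}(3), the pair $(k_1,k_1')$ satisfies the
hypothesis of Lemma~\ref{lem:cross}. Put
\[
Y=(Y_0,Y_0',\bg_{1,t_0}),\quad\tau=\Lambda'_{t_0}-\Lambda_{t_0},\quad
Z=(x_t^\rho,k_t^b),\quad U=(Z,\Lambda),
\]
where $\Lambda$ is the centre of the cell $\Lambda_t^b$. The points
$x_t$ and $x_t'$ are $\delta^\rho$-close. By (F2), $Z$ and $Z'$
determine each other, and $\Lambda'=\Lambda+\tau+O(\delta^b)$. As $U'$
and $U$ have the same law,
\begin{equation}\label{eq:samelaw}
\en\bigl(Z,(\Lambda+\tau)^b\bigr)=\en(U).
\end{equation}

By Lemma~\ref{lem:extremal}(1), applied from time $t_0$,
\[
\mi(Y;x_t^\rho\mid\xi_t^b)\le2^\rho\bigl(\varphi_b-\varphi_b(t-t_0)\bigr).
\]
Moreover $\mi(Y;\xi_t^b)=0$ by (F3), and $\mi(x_t^\rho;k_t^b)=0$ by
(F2) and Lemma~\ref{lem:extremal}(3). Let $t\to\infty$ and diagonalize.
All the properties above are retained, and now $\mi(Y;U)=0$. It remains
to prove that $\en(\Lambda\mid Z)=rb$.

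\medskip\noindent{\it Two futures.}
Put $J_s=I_s+B_b$. This is comparable to $B_b$ for $s\ge s_1$, where
$s_1$ depends only on $b$. Let $0<s\le s_1$, put
$Y_s=(Y_0,Y_0',\bg_{1,1+s})$, and let $Y^*$ be a copy of $Y$ over
$(Y_s,U)$. Let $\tau^*$ be the corresponding value of $\tau$. By
\eqref{eq:copy}, $\mi(Y,Y^*;U)=0$, and the string $\bg_{1,1+s}$ and its
two continuations are jointly generic over $(k_1,k_1')$. Thus
$\tau-\tau^*$ is a cross ratio as in Lemma~\ref{lem:cross}. Its entropy
in $I_s$ is maximal, so
\[
\en(\tau-\tau^*\bmod J_{(1+c_1)s})=[J_s:J_{(1+c_1)s}].
\]

Put $U^*=(Z,(\Lambda+\tau^*)^b)$. By \eqref{eq:samelaw},
\[
\en(U^*)=\en(U)=\en(U\mid Y,Y^*)=\en(U^*\mid Y,Y^*),
\]
so $\mi(Y,Y^*;U^*)=0$. Now $\Lambda+\tau=(\Lambda+\tau^*)+(\tau-\tau^*)$,
and $U^*$ determines both $Z$ and $\Lambda+\tau\bmod J_s$. Therefore
\begin{align*}
\en(\Lambda+\tau\bmod J_{(1+c_1)s}\mid Z,\ \Lambda+\tau\bmod J_s)
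&\ge\en(\tau-\tau^*\bmod J_{(1+c_1)s}\mid U^*)\\
&=[J_s:J_{(1+c_1)s}].
\end{align*}
Sum this over the values $s=s_0(1+c_1)^j\le s_1$, and let $s_0\to0$. We
get $\en((\Lambda+\tau)^b\mid Z)=rb$. By \eqref{eq:samelaw} the same
holds for $\Lambda$.
\end{proof}

\section{Saturation along Subalgebras}\label{sec:sat}

\noindent{\it Notation.}
Let $\FF$ be the ordered field of real sequences of size
$\delta^{-O(1)}$, modulo negligible sequences. A sequence of subspaces
of $\fg$ defines a subspace of $\fg\otimes\FF$ of the same dimension,
and every subspace arises in this way. Subalgebras form a real
algebraic subset of the Grassmannian, and so do $H$-invariant
subspaces. By the \L ojasiewicz inequality, a subalgebra or an
$H$-submodule over $\FF$ is therefore represented by a sequence of real
subspaces with the same properties. We always use such representatives.
A relation holds \emph{over $\FF$} if it holds up to negligible errors.

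\bigskip\noindent{\bf Definition.}
Let $\fl$ be a subalgebra and $\fl_\rho=\fl\cap B_\rho$. A random point
$x$ is \emph{saturated along $\fl$ from level $\rho_0>1$} if
\[
\en(x^\rho\mid x\bmod\fl_{\rho_0}+B_\rho)=(\rho-\rho_0)\dim\fl
\qquad\text{for all }\rho>\rho_0.
\]

The right side is the largest possible value. Hence the conditional
entropy is also maximal between any two nested boxes lying between
$B_\rho$ and $\fl_{\rho_0}+B_\rho$. In particular, saturation passes to
higher levels and to subalgebras. Saturation conditional on a variable
$Y$ implies saturation. Conversely, if $\mi(Y;x^\rho)=0$ for all
$\rho$, then saturation persists conditionally on $Y$, and for typical
values of $Y$.

We next show that families of displacements which preserve the law of
$x$ produce saturation along the group they generate. A \emph{family}
is a map $\psi:\Omega\times K\to\exp B_1$, where $\Omega\subset\RR^m$
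is a fixed cube, with two properties. Its matrix entries are
polynomials of bounded degree, divided by a fixed monomial which does
not vanish on $\Omega$. Also, $\psi(\lambda_0,k)=e$ for some
$\lambda_0\in\Omega$ and all $k$.

We say that $x$ \emph{admits} $\psi$ if for every $\rho$ there are a
point $x'$ with the law of $x$, a parameter $\lambda\in\Omega$, and a
string $\bg$ of positive duration generic over $x^\rho$, such that
\[
\dist(x',\psi(\lambda,g\cdot k_0)x)=O(\delta^\rho),\qquad
\en(\lambda^\rho\mid x^\rho,\bg)=m\rho.
\]
Here $g$ is the product of $\bg$, and $k_0\in K$ is not random. If
$\psi$ does not depend on $k$, the string plays no role.

\begin{lemma}\label{lem:generate}
Let $\psi_1,\dots,\psi_q$ be families, and let $\fl$ be the Lie algebra
of the algebraic group over $\FF$ generated by all the maps
$\psi_j(\cdot,k)$. There is a level, depending only on the families,
from which every $x$ admitting all the $\psi_j$ is saturated along
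$\fl$.
\end{lemma}

\begin{proof}
Put $d=\dim\fl$. By \cite[Proposition~2.2]{Bo}, and since $\FF$ has
characteristic zero, some product
\[
\psi(\lambda,k)=\psi_{j_n}(\lambda_n,k_n)\cdots\psi_{j_1}(\lambda_1,k_1)
\]
has generic rank $d$ in $\lambda=(\lambda_1,\dots,\lambda_n)$. Its
logarithmic derivatives in $\lambda$ lie in $\fl$ over $\FF$, so its
values are negligibly close to $\exp\fl$. We regard $\log\psi$ as a map
to $\fl$. There is a set $S$ of $d$ coordinates for which the
determinant of the corresponding logarithmic derivatives is a Laurent
polynomial that is nonzero over $\FF$. So one of its coefficients is at
least $\delta^{\rho_1-1}$, for some $\rho_1\ge1$. We show that the level
$\rho_0=2\rho_1+2$ works.

Fix $\rho>\rho_0$ and take $\rho'$ much larger. Apply the couplings for
$\psi_{j_1},\dots,\psi_{j_n}$ at precision $\rho'$ one after another,
sampling each from its conditional law given the cell of the current
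point. We obtain $x'$ with the law of $x$, within $O(\delta^{\rho'})$
of $\psi(\lambda,k)x$. By the chain rule, the $n$ strings are jointly
generic over $x^{\rho'}$, and $\lambda^{\rho'}$ has maximal entropy
given $x^{\rho'}$ and the strings. Apply Proposition~\ref{prop:LD}(3),
with (F2), to each $k_j$, and then the Remez inequality to $\lambda$.
It follows that the Jacobian $\mathcal J$ of
$\lambda_S\mapsto\log\psi$ is almost certainly at least
$\delta^{\rho_1}$ in absolute value.

Let $Z$ consist of $x^{\rho'}$, the strings, the coordinates outside
$S$ to precision $\delta^{\rho'}$, and the cube $\cC$ of side
$\delta^{\rho_1+1}$ containing $\lambda_S$. The first and second
derivatives of our map are bounded. So on $3\cC$ it is injective, with
Jacobian comparable to $\mathcal J$, and the image of $3\cC$ contains
the $\delta^{\rho_0}$-neighbourhood in $\fl$ of the image of $\cC$.
Put $\mathcal N=|\mathcal J|\vol\cC$. The image of $\cC$ meets
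$O(\mathcal N\delta^{-\rho_0d})$ cells of level $\rho_0$. The preimage
of a cell of level $\rho$ occupies a proportion
$O(\delta^{\rho d}/\mathcal N)$ of $\cC$. Since $\lambda_S$ has maximal
entropy in $\cC$, we conclude that
\[
\en(x'^\rho\mid Z)-\en(x'^{\rho_0}\mid Z)\ge(\rho-\rho_0)d.
\]
Finally, $Z$ and $x'^{\rho_0}$ determine $x'\bmod\fl_{\rho_0}+B_\rho$.
\end{proof}

Call a line $\RR kv_+\subset\fg$ a \emph{highest line} if $k\in K$ and
$v_+$ is a highest weight vector of a nontrivial irreducible submodule.
It consists of nilpotent elements.

\begin{proposition}\label{prop:propagate}
Let $(x_0,\bg)$ be extremal, and suppose that $x_0$ is saturated along
finitely many highest lines. Let $\fl$ be the subalgebra generated over
$\FF$ by the submodules which they generate. Then the points
$x_1,x_2,\dots$ are saturated along $\fl$ from a common level.
\end{proposition}

\begin{proof}
Let $\rho_0$ be a common level for the lines, and let $\RR k_0v_+$ be
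one of them. Fix an integer $t\ge1$ and put $k=g_{0,t}\cdot k_0$. Given
$\bg_{0,t}$, the point $x_0$ is still saturated along $\RR k_0v_+$. The
element $g_{0,t}$ expands this line and maps it to $\RR kv_+$. So,
given $\bg_{0,t}$, the point $x_t$ is saturated along $\RR kv_+$ from
level $\rho_0$.

Take a copy of $x_t$ over $\bg_{0,t}$ and the cell of $x_t$ modulo
$(\RR kv_+)_{\rho_0}+B_{\rho+\rho_0}$. By
Lemma~\ref{lem:extremal}(3), $\bg_{0,t}$ is generic over $x_t^\rho$.
Thus $x_t$ admits the family $\exp(\delta^{\rho_0}\lambda\,kv_+)$.
These families do not depend on $t$, and the group they generate has
Lie algebra $\fl$. Apply Lemma~\ref{lem:generate}.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and
Theorem~\ref{thm:product}}\label{sec:proof}

Both theorems will follow from the next result, which says that every
admissible walk eventually has nearly full entropy.

\begin{theorem}\label{thm:full}
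We have $\varphi=2\dim G$.
\end{theorem}

We prove it through five claims. Consider the subalgebras which are
generated over $\FF$ by nontrivial irreducible submodules, and along
which the initial point of some extremal walk is saturated. The zero
algebra is one of them. Let $\fl$ be one of maximal dimension.

\begin{claim}\label{cl:max}
If the initial point of an extremal walk is saturated along $\fl$ and
along a highest line, then that line lies in $\fl$ over $\FF$.
\end{claim}

\begin{proof}
Otherwise Proposition~\ref{prop:propagate} gives a larger algebra for
the walk restarted at time $1$.
\end{proof}

By Proposition~\ref{prop:propagate}, we may fix an extremal walk such
that all the points $x_j$, $j=0,1,2,\dots$, are saturated along $\fl$
from one level $\rho_0$. Choose an orthogonal decomposition
$\fg=\bigoplus V_i$ into irreducibles such that $\fl$ is a sum of some
of them. Let $\chi_i$ be the highest weight of $V_i$, and put
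$l_i=\chi_i(\sigma_\mu)$. We may assume that $\rho_0>1+\max l_i$. Put
\[
\fb_t=\bigoplus_i\,(V_i\cap B_{\rho_0+tl_i}).
\]
The constituents of $V_i\otimes V_{i'}$ have top exponent at most
$l_i+l_{i'}$. Hence
$[\fb_t,\fb_t]\subset C\delta^{\rho_0}\fb_t\subset C\delta\,\fb_{t+1}$,
and $\fb_t$ is a box.

For integers $j,t\ge0$, let $x_j'$ be a copy of $x_j$ over
$x_j\bmod\fb_t$ and the steps after time $j$. Write
$x_j'=\exp(w)x_j$, with $w\in C\fb_t$. Let $w_i$ be the components of
$w$, and $w^0$ its $H$-fixed part.

\begin{claim}\label{cl:drift}
For every $\rho$ there is $t(\rho)$ such that, for all $t\ge t(\rho)$
and all $j$, almost certainly
\[
\|w_i\|\le\delta^{\rho+tl_i}\ \text{ if }l_i>0\text{ and }
V_i\not\subset\fl,\qquad
\dist([w^0,v],\fl)\le\delta^\rho\|v\|\ \text{ for all }v\in\fl.
\]
\end{claim}

\begin{proof}
Suppose that this fails for some $\rho$ and arbitrarily large $t$. For
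such a $t$, restart at the corresponding time $j$, and condition on the
event that the conclusion fails. By \eqref{eq:copy} the steps are
generic over $(x_0,x_0')$. By Lemma~\ref{lem:piece} both walks remain
extremal, and they remain saturated at all integer times.

Give both walks the frame $(e,0)$, and put
\[
z=x_t,\quad z'=x_t',\quad\xi_t=(k,\Lambda),\quad
Y=(x_0,x_0',\bg_{0,t/2}).
\]
Then $z'=\exp(\Ad(g_{0,t})w)z$. Let $v_i$ be a unit highest weight
vector of $V_i$. By Lemma~\ref{lem:rankone},
\[
\Ad(g_{0,t})w=w^0+\sum_{l_i>0}a_ie^{\chi_i(\Lambda)}kv_i+O(\delta^{ct}),
\qquad|a_i|=\delta^{o(1)-tl_i}\|w_i\|,
\]
where $w^0$ and the $a_i$ are functions of $Y$. By
Lemma~\ref{lem:extremal}(1) and Proposition~\ref{prop:cocycle}, for all
integers $b,\rho'$,
\[
\mi(Y,\xi_t^b;z^{\rho'})\le2^{\rho'}\bigl(\varphi-\varphi_b(t/2)\bigr)
\longrightarrow0\qquad(t\to\infty),
\]
and the same holds for $z'$. By (F3), $\Lambda^b$ has entropy $rb$
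given $Y$ and $k^{b'}$, once $t$ is large.

Diagonalize as $t\to\infty$. Then condition on typical values of $Y$,
of the integer part of $\Lambda$ in a fixed basis, and of $k^{b'}$,
where $b'$ tends to infinity slowly with the index. We may now regard
$k$ as nonrandom. Let $\lambda$ be the fractional part of $\Lambda$,
and let $\fv$ be the span of the vectors $kv_i$ with $l_i>0$. It is a
nilpotent subalgebra, normalized by $w^0$. By Lemma~\ref{lem:piece} we
have reached the following situation.
\begin{enumerate}
\item[(a)] The points $z$ and $z'$ are initial points of extremal
walks, and are saturated along $\fl$.
\item[(b)] For all $b$ and $\rho'$, the entropy of $\lambda^b$ given
$z^{\rho'}$, or given $z'^{\rho'}$, is $rb$.
\item[(c)] Up to a negligible error $z'=q(\lambda)z$, where
\[
q(\lambda)=h_\lambda\exp(w^0+u)h_\lambda^{-1},\qquad
h_\lambda=k\exp(\lambda)k^{-1}.
\]
Here $w^0$ and $u\in\fv$ are nonrandom, of norm at most
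$\delta^{\rho_0-o(1)}$.
\item[(d)] Over $\FF$, either $u\notin\fl$, or $w^0$ does not normalize
$\fl$.
\end{enumerate}
Write $q(\lambda)=n(\lambda)\exp(w^0)$, where
$n(\lambda)=h_\lambda n(0)h_\lambda^{-1}\in\exp\fv$.

Take a copy $(z'^*,\lambda^*)$ of $(z',\lambda)$ over $z^{\rho'}$. Then
$z'^*$ is within $O(\delta^{\rho'})$ of
$n(\lambda^*)n(\lambda)^{-1}z'$. By (b), the pair
$(\lambda,\lambda^*)$ has maximal entropy given $z'^{\rho'}$. Thus $z'$
admits the family $n(\lambda^*)n(\lambda)^{-1}$, which is a Laurent
polynomial in the exponentials of the fundamental weights. By
Lemma~\ref{lem:generate}, $z'$ is saturated along the Lie algebra of
the algebraic subgroup of $\exp\fv$ generated by this family.

That subgroup is normalized by the torus containing the $h_\lambda$.
It contains $n(0)$, because a cocharacter of the torus contracts $\fv$.
Its Lie algebra is a sum of weight spaces, and hence of highest lines.
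By Claim~\ref{cl:max} it lies in $\fl$. Therefore
$n(\lambda)\in\exp(\fl\cap\fv)$ over $\FF$, for all $\lambda$.

By (b), $z'$ remains saturated along $\fl$ given $\lambda^b$, for every
$b$. By (c), $z$ is then saturated along
$\Ad(q(\lambda))^{-1}\fl=\Ad(\exp(-w^0))\fl$, conditionally on
$\lambda$ to any fixed precision, and hence unconditionally. Since
$\exp(w^0)$ commutes with $H$, this algebra is again generated by
nontrivial irreducible submodules. By Claim~\ref{cl:max} it equals
$\fl$. As $w^0$ is small, it follows that $w^0$ normalizes $\fl$ over
$\FF$. The Campbell--Hausdorff formula now gives
$w^0+u=\log(n(0)\exp w^0)\in w^0+\fl$. This contradicts (d).
\end{proof}

Call a discrete function of $x_j$ \emph{transversal} if it is
determined by $x_j\bmod\fb_t$ for some $t$, and also by
$x_j\bmod\fl_{\rho_0}+B_\rho$ for some $\rho$.

\begin{claim}\label{cl:count}
There is a constant $D$ such that, for every $j$, each transversal
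function of $x_j$ almost certainly lies in a nonrandom set of at most
$\delta^{-D}$ values.
\end{claim}

\begin{proof}
Write $x=x_j$, and put $t_1=t(\rho_0+\max l_i)$. For $t\ge t_1$,
Claim~\ref{cl:drift} gives $w\in C(\fb_{t+1}+\fl\cap\fb_t)$. So $x$
determines the cell of its copy modulo $\fb_{t+1}+\fl\cap\fb_t$. By
conditional independence and (G2), $x\bmod\fb_t$ determines the cell of
$x$ modulo this box. Summing the resulting bounds, we get
\begin{equation}\label{eq:upper}
\en(x\bmod\fb_t\mid x\bmod\fb_{t_1})\le
[\fl\cap\fb_{t_1}:\fl\cap\fb_t]\qquad(t\ge t_1),
\end{equation}
where the index is computed in $\fl$.

Let $\zeta$ be transversal. Take $t$ large, and then $\rho$ large. The
cell $Z=x\bmod(\fl\cap\fb_{t_1})+B_\rho$ determines both $\zeta$ and
$x\bmod\fb_{t_1}$. By saturation, $\en(x\bmod\fb_t\mid Z)$ equals the
right side of \eqref{eq:upper}. Since $x\bmod\fb_t$ determines $\zeta$,
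the left side of \eqref{eq:upper} is at least
\[
\en(\zeta\mid x\bmod\fb_{t_1})+\en(x\bmod\fb_t\mid Z).
\]
Hence $\en(\zeta\mid x\bmod\fb_{t_1})=0$. The number of cells modulo
$\fb_{t_1}$ is $\delta^{-O(1)}$, independently of $j$ and $\zeta$. The
claim follows by Markov's inequality for the information function.
\end{proof}

The next claim is a closing lemma. Let $\fs$ be an $H$-invariant
subspace representing the subalgebra $\fh+\fl$ over $\FF$.

\begin{claim}\label{cl:closing}
We have $\fs=\fg$.
\end{claim}

\begin{proof}
Put $\zeta(x)=\Ad(\hat x^{-1})\fs$, a point of a Grassmannian. We first
check that $\zeta(x_j)^\rho$ is transversal for every $\rho$. The
representatives of two nearby points differ by the small displacement
and by one of $\delta^{-o(1)}$ elements of $\Gamma$. Over $\FF$, the
algebra $\fl$ normalizes $\fs$, which gives the second condition. For
the first, consider the displacement $w$ in Claim~\ref{cl:drift}, with
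$t$ large. Its nonfixed part is $O(\delta^{ct})$, while $w^0$
centralizes $\fh$ and normalizes $\fl$ to as high a precision as we
wish. So $x_j$ determines $\zeta(x_j')^\rho$, and we conclude as in the
proof of Claim~\ref{cl:count}.

\medskip\noindent{\it Lattice elements which nearly fix $\zeta$.}
Fix an integer $s$, large in terms of $D$. For $j\ge s$ put
$y=x_{j-s}$ and $g=g_{j-s,j}$. Call a product $g'$ of $sT$ steps a
\emph{companion} of $g$ if $\hgt(g'y)\le\delta^{-o(1)}$ and
$\zeta(g'y)^\rho=\zeta(gy)^\rho$. Here the bound on the height is a
fixed sequence which $\hgt(x_j)$ almost certainly obeys. By
Claim~\ref{cl:count} and (G1), the companions almost certainly have
$\mu^{*sT}$-measure at least $\delta^{D+1}$.

For a companion $g'$ put $x'=g'y$ and
\[
\gamma=\hat x_j^{-1}g\,g'^{-1}\hat x'\in\Gamma.
\]
Then $\|\gamma^{\pm1}\|\le\delta^{-Cs}$. As $\fs$ is $H$-invariant,
$\Ad(\gamma)\zeta(x')=\zeta(x_j)$. So $\gamma$ moves $\zeta(x_j)$ by at
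most $\delta^{\rho-Cs}$.

If two companions $g',g''$ give the same $p_i(\gamma)$, then
$\|p_i(g'g''^{-1})\|\le\delta^{-o(1)}$. For fixed $g''$ this has
probability at most $\delta^{cs}$. To see this, choose a unit vector
$v$ in a nontrivial irreducible submodule of $\fg_i$ with
$\|g''^{-1}v\|\ge1$, and apply Proposition~\ref{prop:LD}(2) to
$g''^{-1}v$. If $cs>D+2$, the number of distinct values of
$p_i(\gamma)$ thus tends to infinity. The finite subgroups of
$\operatorname{GL}(\fg_{i,\ZZ})$ have bounded order. So a bounded
number of the elements $\gamma$ generate a group with infinite image in
every factor.

Now choose one typical realization of the walk. It satisfies the
foregoing for all $j\ge s$ and all $\rho$, as well as (D1) and (D2).
Let $\rho$ tend to infinity slowly with the index, and pass from the
representatives $\hat x_j$ to $\tilde x_j$. We obtain finite sets
$\Sigma_j\subset\Gamma$, each generating a group with infinite image in
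every factor. Since $H$ preserves $\fs$, for all $\gamma\in\Sigma_j$
and all $j'$ the element $\tilde x_{j'}\gamma\tilde x_{j'}^{-1}$
preserves $\fs$ over $\FF$. Its norm is at most
$\delta^{-C(s+|j-j'|)}$.

\medskip\noindent{\it A rational subspace which stays short.}
For an interval $Q$ of integers $\ge s$, let
$\cA(Q)\subset\operatorname{End}(\fg_\QQ)$ be the unital algebra
generated by the $\Ad(\Sigma_j)$ with $j\in Q$. It has a basis
consisting of words of bounded length in these generators. The minimum
of $\dim\cA(Q)$ over intervals of length $\ell$ is nondecreasing in
$\ell$, so it is constant for $\ell\ge\ell_0$. Take a long interval $Q$
which attains this minimum. Then $\cA:=\cA(Q)$ equals $\cA(Q')$ for
every subinterval $Q'$ of length $\ell_0$. Put
\[
\fm=\{v\in\fg_\QQ:\ad v\in\cA\}.
\]
For each $j\in Q$, the algebra $\cA$ has a basis of integral matrices
whose conjugates by $\tilde x_j$ have norm at most
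$\delta^{-C(s+\ell_0)}$. By (D1) and Cramer's rule, the vector $v_\fm$
attached to $\fm$ satisfies $\|\tilde x_jv_\fm\|\le\delta^{-\rho_1}$
for all $j\in Q$. Here the integer $\rho_1$ does not depend on the
length of $Q$. Take that length greater than $A_1\rho_1$. Then (D2)
shows that $\fm$ is an ideal.

The algebra $\cA$ is the linear span of the group generated by the
$\Ad(\Sigma_j)$, $j\in Q$. So $\fm$ contains the Lie algebra of the
Zariski closure of that group, which projects nontrivially to every
factor. Hence $\fm=\fg_\QQ$. By Cramer's rule again, the operators
$\ad v$, for $v$ in a basis of $\fg_\ZZ$, are linear combinations of
the basis words with coefficients of size $\delta^{-O(1)}$. It follows
that $\fs$ is an ideal over $\FF$. The ideals of $\fg\otimes\FF$ are
sums of factors, as $\FF$ is an ordered field containing $\RR$. Since
$\fh\subset\fs$ projects nontrivially to every factor, $\fs=\fg$.
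\end{proof}

\begin{claim}\label{cl:all}
We have $\fl=\fg$.
\end{claim}

\begin{proof}
Over $\FF$, the algebra $\fl$ is normalized by $\fh$ and by itself. By
Claim~\ref{cl:closing} it is an ideal, and $\fh$ maps onto $\fg/\fl$.
Suppose that it omits the factor $\fg_i$. Then $p_i(H)=G_i$, so $\fg_i$
has no nonzero $H$-fixed vector, and $p_i(\fb_t)\subset CB_{ct}$.
Therefore $p_i(x_j)^\rho$ is transversal, and
$\en(p_i(x_j)^\rho)\le D$ for all $j$ and $\rho$. But (D3) and (G1)
give $\en(p_i(x_{A_2\rho})^\rho)=\rho\dim G_i$. For large $\rho$ this
is a contradiction.
\end{proof}

\noindent{\bf Completion of the proof of Theorem~\ref{thm:full}.}
Fix $\rho$ and take $t$ large. By Lemma~\ref{lem:regular}, the points
which are not $(tT,\delta^\rho)$-regular are covered by cells of level
$\rho+Ct$ whose total measure is at most $\delta^{\rho_0\dim G+1}$.
Their union occupies a proportion $O(\delta)$ of any cell of level
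$\rho_0$. Since $x_0$ is saturated along $\fg$, it almost certainly
avoids this union. By (G1), $\en(x_t^\rho)=\rho\dim G$. The walk is
extremal, so $\en(x_t^\rho)$ does not depend on $t$. Hence
$\varphi=\sum_\rho2^{-\rho}\rho\dim G=2\dim G$. \qed

\subsection*{Proof of Theorem~\ref{thm:product}}

Suppose that the theorem fails for each of the values $A=1,2,\dots$. We
obtain sequences $x,R,n$ satisfying its hypotheses, and functions $f$
with $\|f\|_\infty,\operatorname{Lip}(f)\le2$ and $\int f\,dm_X=0$,
such that $P^nf(x)>AR^{-1/A}$. In particular $R^{1/A}\to\infty$. Put
$T=\lfloor A^{-1/2}\log R\rfloor$. Then
\[
T\to\infty,\qquad\frac{\log R}{T}\to\infty,\qquad
\frac{n}{\log(R/\omega_R(x))}\to\infty,\qquad
P^nf(x)\ge\theta:=R^{-1/A}=\delta^{o(1)}.
\]

Fix a small rational $\eps>0$, and put $n_1=\lfloor\eps T\rfloor$ and
$F=P^{n_1}f$. Then $\operatorname{Lip}(F)\le\delta^{-1/2}$, and
$\|F\|_2\le C\delta^{c\eps}$ by \eqref{eq:gap}. So the
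$\delta$-neighbourhood of $E=\{F\ge\theta/2\}$ has measure at most
$\delta^{c\eps}$. The independent $\mu$-walk from $x$ lies in $E$ at
step $n-n_1$ with probability at least $\theta/4$. Condition it on this
event. The resulting law has density at most $\delta^{-o(1)}$ with
respect to the original one.

For any fixed integer $t$, let $x_0$ be the position of the conditioned
walk at step $n-n_1-tT$, and let $\bg$ be a string of subsequent steps
whose duration tends to infinity. The density bound shows that $\bg$ is
generic over $x_0$. It also shows that events of original probability
at most $\delta^{c}$, for fixed $c>0$, are almost certainly avoided.
Thus (D1) and (D2) follow from Proposition~\ref{prop:avoid}.

For (D3), Lemma~\ref{lem:regular} gives a function of Lipschitz norm
$\delta^{-O(1)}$ and integral $O(\delta^\rho)$ which majorizes the
indicator of the nonregular points of $X_i$. The quantity $R^{-1}$ is
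negligible. By the hypothesis on the factors, the original probability
of failure is therefore $O(\delta^\rho)$.

So $(x_0,\bg)$ is admissible. But $x_t\in E$, whence
$\en(x_t^1)\le\dim G-c\eps$. This gives
$\varphi(t)\le2\dim G-c\eps/2$ for every $t$, contradicting
Theorem~\ref{thm:full}. \qed

\medskip
Theorem~\ref{thm:main} is the case in which no $p_i(H)$ equals $G_i$.

\section{Some Consequences}

It remains to deduce the three corollaries of the introduction.

\subsection*{Proof of Corollary~\ref{cor:measure}}

For a stationary measure we have $\nu=\int\mu^n_x\,d\nu(x)$, so
$\Delta(\nu)\le\int\Delta(\mu^n_x)\,d\nu(x)$. Let $n\to\infty$, and use
Theorem~\ref{thm:main} and dominated convergence.

An embedded ball of radius $\eps<1$ supports a nonnegative function
with $\|f\|_\infty+\operatorname{Lip}(f)\le1$ and integral at least
$c\eps^{\dim G+1}$. It has positive $\mu^n_x$-measure as soon as this
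number exceeds $\Delta(\mu^n_x)$. The second statement follows on
enlarging $A$. \qed

\subsection*{Proof of Corollary~\ref{cor:algebraic}}

Let $v\in\cV$. The orbit $\Gamma v$ is discrete, so
$g\operatorname{Stab}_G(v)\Gamma/\Gamma$ is closed. It is a proper
subset of $X$, because $G$ does not fix $v$. As $Wx$ is dense, it
follows that $(gv)'\ne0$.

The map $v\mapsto(gv)'$ is linear and defined over a fixed number
field. If $\|gv\|\le R$, then $\|v\|\le CR$. The coordinates of $(gv)'$
thus have bounded denominators, and their conjugates have size $O(R)$.
By Liouville's inequality, $\omega_R(x)\ge cR^{-C}$. Apply
Theorem~\ref{thm:main} with $R=e^{cn}$, for small $c$ and large $n$.
\qed

\subsection*{Proof of Corollary~\ref{cor:product}}

Let $p_i(H)=G_i$. The theorem ``Effective equidistribution II'' of
\cite{BH2} applies to the image of $\mu$ in $G_i$. It gives a constant
$A'>1$ such that $\Delta(\mu^m_y)\le R_1^{-1}$ for $y\in X_i$ and
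$R_1\ge2$, whenever
\[
m\ge A'\log R_1+A'\max\bigl\{|\log\dist(y,F_{i,R_1^{A'}})|,\
\dist(y,e\Gamma_i)\bigr\}.
\]
Take the same $A'$ for all such $i$, and put $R_1=R^{1/A'}$. If
$R_1<2$, the assertion is trivial for large $A$. Otherwise, for large
$A$ the displayed condition holds with $y=p_i(x)$ for all $m\ge n/2$.
Since $\omega_{R_1}(x)\ge\omega_R(x)$, Theorem~\ref{thm:product}
applies with $R_1$ in place of $R$. \qed

\end{document}
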